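\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{geometry}
\def\H{{\mathcal{H}}}
\def\CC{\mathbb{C}}
\def\DD{\mathbb{D}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\SL{{\rm SL}}
\def\ca{c_{\rm area}}
\def\Sp{{\rm Spec}}

\begin{document}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}

\title{A Hodge bound for Lyapunov exponents and their extremal values in large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare the Lyapunov exponents $\lambda_i$ of an arbitrary $\SL_2(\RR)$-invariant measure on a stratum of abelian differentials with the orders of the zeros. We show that the numbers $\lambda_i$ and $1-\lambda_i$ majorize the spectrum of the singularities. This gives a quadratic companion to the Eskin-Kontsevich-Zorich formula, $\sum\lambda_i^2\geq\frac{\pi^2}{3}\ca$, which is sharp in every genus. It also implies that $\lambda_2\geq 1/5-O(1/g)$ for all measures. Explicit examples show that $1/5$ cannot be replaced by any number larger than $2/9$.
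\end{abstract}

\maketitle

\section{Introduction}

\subsection{Lyapunov exponents}
Let $\mu=(k_1,\ldots,k_n)$ be a vector of integers $k_i\geq2$ with $\sum(k_i-1)=2g-2$ and $g\geq 2$. We write $\H_1(\mu)$ for the moduli space of objects $(C,x_1,\ldots,x_n,\omega)$, where:
\begin{itemize}
\item $C$ is a compact connected Riemann surface of genus $g$;
\item $\omega$ is a holomorphic $1$-form of area one that vanishes to order $k_i-1$ at $x_i$.
\end{itemize}
The {\em principal stratum} corresponds to $\mu=(2,\ldots,2)$. By an {\em invariant measure} we mean an ergodic $\SL_2(\RR)$-invariant probability measure $\nu$ on $\H_1(\mu)$. Such a measure has an area Siegel-Veech constant $\ca\geq 0$. The Hodge bundle over the Teichm\"uller flow has Lyapunov exponents $\pm\lambda_i$ with respect to $\nu$, where $1=\lambda_1\geq\ldots\geq\lambda_g\geq0$. The Eskin-Kontsevich-Zorich formula states that
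\begin{equation}\label{for:EKZ}
\sum_{i=1}^g\lambda_i=\kappa(\mu)+\frac{\pi^2}{3}\ca,\qquad\text{where}\quad \kappa(\mu)=\sum_{i=1}^n\frac{k_i^2-1}{12k_i}
\end{equation}
(see~\cite[Theorem 1]{EKZ}; its hypotheses hold for all invariant measures by~\cite{EskMir} and~\cite{AMY}).

We define the {\em spectrum} of $\mu$ to be the family of $2g-2$ rational numbers
$$
\Sp(\mu)=\left(j/k_i\right)_{1\leq i\leq n,\ 1\leq j\leq k_i-1}.
$$
It is the union of the spectra of the singularities of the function $\int\omega$. Our main result shows that it constrains the way in which the sum~\eqref{for:EKZ} is shared between the exponents.

\begin{theorem}\label{th:main}
For every invariant measure on $\H_1(\mu)$, the $2g-2$ numbers $\lambda_i$ and $1-\lambda_i$ $(2\leq i\leq g)$ majorize $\Sp(\mu)$. That is, for every convex function $\varphi:[0,1]\to\RR$ we have
\begin{equation}\label{for:main}
\sum_{i=2}^g\big(\varphi(\lambda_i)+\varphi(1-\lambda_i)\big)\geq\sum_{y\in\Sp(\mu)}\varphi(y).
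\end{equation}
\end{theorem}

\begin{corollary}\label{cor:squares}
Every invariant measure satisfies
$$
\lambda_1^2+\ldots+\lambda_g^2\geq\frac{\pi^2}{3}\ca .
$$
Equality holds if and only if the two families of Theorem~\ref{th:main} agree up to order.
\end{corollary}

\subsection{Large genus analysis}
For the Masur-Veech measures of non-hyperelliptic components, the volumes and Siegel-Veech constants are well understood in large genus (see~\cite{Agg},~\cite{CMSZ} and~\cite{Sau}). In particular $\ca$ tends to $1/2$, which determines the sum~\eqref{for:EKZ} up to $o(1)$. For the individual exponents of these measures, Kontsevich and Zorich conjectured in~\cite{KonZor} that $\lambda_2$ tends to $1/2$.

Here we ask what large genus forces on {\em every} invariant measure. This is a question about every translation surface: by~\cite{ChaEsk}, almost all directions on a given surface have the exponents of its orbit closure.

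\begin{theorem}\label{th:lower}
For every invariant measure in genus $g$ and every $2\leq m\leq g$, we have
$$
\lambda_m\geq\frac15-\frac{5\,(m-1)}{3\,(g-1)}.
$$
\end{theorem}

One might expect the optimal constant to be the value $1/2$ of square-root cancellation, and $\lambda_g$ to tend to zero. Both expectations are false.

\begin{theorem}\label{th:examples}
There exist square-tiled surfaces of genus $g$ whose exponents are $(1,\lambda,\ldots,\lambda)$ with:
\begin{itemize}
\item $\lambda=1/2$, in the principal stratum, for all $g\geq2$;
\item $\lambda=1/4$, in the principal stratum, for all odd $g\geq3$;
\item $\lambda=2/9$, in $\H_1(3,\ldots,3)$, for all $g\geq 7$ congruent to $1$ modulo $6$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor:extremal}
Let $L_g$ be the infimum of $\lambda_2$ over all invariant measures in genus $g$. Then
$$
\frac15\leq\liminf_{g\to\infty}L_g\leq\frac29 .
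$$
If we only allow zeros of order at most two, this lower limit is $2/9$. If we only allow the principal stratum, it is $1/4$. Moreover, in every genus the maximum of $\lambda_g$ is $1/2$.
\end{corollary}

\subsection{Comments and related works}
The closest earlier result is due to Yu and Zuo~\cite{YuZuo}. Over a Teichm\"uller curve, they filter the Hodge bundle by orders of vanishing at the points $x_i$. Together with Clifford's theorem, this bounds the Harder-Narasimhan slopes from above in terms of $\Sp(\mu)$. Yu conjectured, by analogy with the Katz-Mazur inequality, that the Lyapunov polygon lies above the Harder-Narasimhan polygon~\cite{Yu}. This was proved by Eskin, Kontsevich, M\"oller and Zorich~\cite{EKMZ}. The bound $\lambda_g\leq1/2$ for Teichm\"uller curves follows from these works.

We take from them the use of jets at the zeros and the comparison of holomorphic and dynamical growth rates, which goes back to Kontsevich and Forni~\cite{For}. We add the following observation. Independent jets produce small exponents. A linear relation between jets produces a meromorphic function, and hence a large exponent. The two effects are measured by a single holomorphic section, so that no information on special divisors is needed. We make three further remarks.
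\begin{itemize}
\item Equality holds in~\eqref{for:main}, for all $\varphi$ at once, in every genus. This is the case for the first family of Theorem~\ref{th:examples}. It is also the case for the double regular $(2g+1)$-gon, whose exponents are the numbers $(2i-1)/(2g-1)$ (see~\cite{BouMoe}).
\item Formula~\eqref{for:EKZ} alone gives $\lambda_2\geq1/6-O(1/g)$. It gives the optimal constants when all zeros have order at most two. Theorem~\ref{th:main} is needed for zeros of large order.
\item The surfaces of Theorem~\ref{th:examples} are cyclic covers, and their exponents are computed from~\eqref{for:EKZ} and a symmetry argument. Siegel-Veech constants of related covers were studied in~\cite{Sch} and~\cite{ACMSS}. Explicit spectra of cyclic covers of the pillowcase were obtained in~\cite{EKZ2}.
\end{itemize}

We do not determine the exact value of $\liminf L_g$, and we do not prove the Kontsevich-Zorich conjecture. Theorem~\ref{th:examples} shows that the lower bound in this conjecture cannot follow from an argument valid for all invariant measures.

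\section{The jet inequality}

\subsection{Notation}
We denote by $I$ the set of pairs $(i,j)$ with $1\leq i\leq n$ and $1\leq j\leq k_i-1$. For $J\subset I$ we set
$$
A(J)=\sum_{(i,j)\in J}\frac{j}{k_i}.
$$
The purpose of this section is to prove the following inequality.

\begin{proposition}\label{prop:jets}
Fix an invariant measure and a subset $J\subset I$. There exist integers $0\leq r,s\leq g-1$ with $r+s=|J|$ such that
\begin{equation}\label{for:jets}
\sum_{i=g-r+1}^{g}\lambda_i+\sum_{i=2}^{s+1}(1-\lambda_i)\leq A(J).
\end{equation}
If $J=\{(i,1)\}$, then we can take $r=1$.
\end{proposition}

Let $X=(C,x_1,\ldots,x_n,\omega)$ be a point of $\H_1(\mu)$. We write the points of the unit disc $\DD$ as $z=e^{2i\theta}\tanh t$, with $t\geq0$. The form
$$
\omega_z=\omega+z\,\overline\omega
$$
is holomorphic for a unique complex structure $C_z$ on the underlying surface. Its periods depend holomorphically on $z$, so the curves $C_z$, the points $x_i$ and the forms $\omega_z$ constitute a holomorphic family. The form $(\cosh t)\,\omega_z$ has area one and defines the point
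$$
X_z=r_\theta\, g_t\, r_{-\theta}X\in\H_1(\mu).
$$
Here $g_t$ is the Teichm\"uller flow and $r_\theta$ is the rotation of angle $\theta$. We will also use the following notation.
\begin{itemize}
\item $H=H^1(C,\CC)$, and $F_z=H^{1,0}(C_z)$. The spaces $F_z$ form a holomorphic subbundle of $\DD\times H$.
\item $H^0\subset H$ is the symplectic orthogonal of the tautological plane $\langle\omega,\overline\omega\rangle$, and $F^0_z=F_z\cap H^0$. We have the orthogonal decomposition $F_z=\CC\omega_z\oplus F_z^0$.
\item $\|\cdot\|_z$ is the Hodge norm of $C_z$ on $H$, and the norm that it induces on duals, exterior powers and tensor products. The identity $C\to C_z$ is $e^{2t}$-quasiconformal, so on $H$ we have
\begin{equation}\label{for:qc}
e^{-t}\|v\|_0\leq\|v\|_z\leq e^t\|v\|_0 .
\end{equation}
\end{itemize}
A {\em Hodge subbundle} is an $\SL_2(\RR)$-invariant subbundle $W$ of the bundle $H^1(C,\RR)$ such that $W_\CC=W^{1,0}\oplus W^{0,1}$. We allow it to be defined only on a finite ergodic cover of $\nu$. It is symplectic. If its rank is $2h$, we denote its exponents by $\pm\lambda_i^W$, with $\lambda^W_1\geq\ldots\geq\lambda_h^W\geq0$. The exponents of $H^0$ are $\pm\lambda_2,\ldots,\pm\lambda_g$.

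\subsection{Growth along a Teichm\"uller disc}

\begin{lemma}\label{lem:sub}
Let $\Psi$ be a holomorphic map from $\DD$ to a finite dimensional normed space. Assume that $\Psi$ is not identically zero and that $\|\Psi(z)\|\leq Ke^{Kt}$ for some constant $K$. Assume also that, for some sequence $t_l\to\infty$ and almost all $\theta$,
$$
\limsup_{l\to\infty}\frac1{t_l}\log\|\Psi(e^{2i\theta}\tanh t_l)\|\leq\beta .
$$
Then $\beta\geq0$.
\end{lemma}

\begin{proof}
The function $\log\|\Psi\|$ is subharmonic and not identically $-\infty$. Its means over the circles $|z|=\tanh t$ are thus bounded from below for $t\geq1$. We divide these means by $t_l$ and apply Fatou's lemma, which is allowed because $t^{-1}\log\|\Psi\|$ is bounded from above for $t\geq 1$.
\end{proof}

\begin{lemma}\label{lem:growth}
Let $W$ be a Hodge subbundle of rank $2h$. For almost all $X$ the following holds.
\begin{itemize}
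\item For almost all $\theta$ and all $0\leq b\leq h$, the identity map from $(\bigwedge^bW_\CC,\|\cdot\|_z)$ to $(\bigwedge^bW_\CC,\|\cdot\|_0)$ has norm $\exp\big((\lambda_1^W+\ldots+\lambda_b^W)t+o(t)\big)$.
\item The line bundle $\bigwedge^hW^{1,0}_z$ has a nowhere vanishing holomorphic section $\delta_z$ such that $\|\delta_z\|_z=O(e^{ht})$ on $\DD$ and, for almost all $\theta$,
$$
\|\delta_z\|_z=\exp\big(-(\lambda_1^W+\ldots+\lambda_h^W)t+o(t)\big).
$$
\end{itemize}
\end{lemma}

\begin{proof}
The measure is invariant under rotations. Thus for almost all $X$ and almost all $\theta$, the point $r_{-\theta}X$ is regular in the sense of Oseledets. The first statement follows, since a symplectic map and its inverse have the same singular values.

Let $L$ be a real Lagrangian subspace of $W$, and let $\ell$ generate $\bigwedge^hL$. At a regular point, the vectors of $\bigwedge^hW$ whose exponent is smaller than $\lambda^W_1+\ldots+\lambda^W_h$ form a linear subspace. This subspace does not contain $\ell$ if $L$ is the sum of the unstable space and of a Lagrangian subspace of the neutral space. Hence the spaces $L$ for which it contains $\ell$ form a proper algebraic subset of the Lagrangian Grassmannian, which has measure zero. By Fubini's theorem we can choose $L$ such that
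$$
\|\ell\|_z=\exp\big((\lambda_1^W+\ldots+\lambda_h^W)t+o(t)\big)
$$
for almost all $\theta$.

We have $W_z^{1,0}\cap L_\CC=0$. So we can define a holomorphic section $\delta_z$ by asking that $\delta_z\wedge\ell$ be the symplectic volume element, whose Hodge norm is independent of $z$. If $\ell_1,\ldots,\ell_h$ is an orthonormal basis of $L$ for $\|\cdot\|_z$, then the classes $(\ell_j+i*\ell_j)/\sqrt2$ form an orthonormal basis of $W_z^{1,0}$. Computing $\delta_z\wedge\ell$ in these bases, we see that $\|\delta_z\|_z\|\ell\|_z$ is constant. The second statement follows from this and from~\eqref{for:qc}.
\end{proof}

\subsection{Principal parts}
Near $x_i$, let $w_i$ be a coordinate on $C_z$ such that $w_i^{k_i}=\int_{x_i}\omega_z$. As $\DD$ is simply connected, we can choose it to depend holomorphically on $z$. We identify a vector $a\in\CC^I$ with the collection $P_a$ of the principal parts $\sum_ja_{i,j}w_i^{-j}$. We define two maps of holomorphic vector bundles on $\DD$,
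$$
F_z^0\overset{p_z}{\longrightarrow}\CC^I\overset{e_z}{\longrightarrow}F_z^*.
$$
Here $p_z(\alpha)$ is the collection of principal parts of the function $\alpha/\omega_z$, and
$$
e_z(a)(\alpha)=\sum_{i=1}^n{\rm Res}_{x_i}(P_a\,\alpha).
$$

\begin{lemma}\label{lem:exact}
The map $p_z$ is injective, its image is the kernel of $e_z$, and $e_z$ has rank $g-1$.
\end{lemma}

\begin{proof}
If $p_z(\alpha)=0$, then $\alpha/\omega_z$ is constant, and so $\alpha=0$. By Serre duality, $e_z(a)=0$ if and only if there is a meromorphic function $f$ with principal parts $P_a$ and no other pole. In this case $f\omega_z$ is holomorphic, because $j\leq k_i-1$ for all $(i,j)\in I$. It lies in $F_z^0$ after adding a suitable constant to $f$. The last statement follows from $|I|=2g-2$.
\end{proof}

We endow $\CC^I$ with the Hermitian norm
$$
|a|_z^2=\sum_{(i,j)\in I}|a_{i,j}|^2(\cosh t)^{2j/k_i}.
$$
This is the Euclidean norm of the coefficients of $P_a$ in the coordinates $(\cosh t)^{1/k_i}w_i$, which are those attached to the surface $X_z$ of area one.

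\begin{lemma}\label{lem:estimates}
There is a measurable function $R:\H_1(\mu)\to[1,\infty)$ such that $R(X_z)\leq e^{2t}R(X)$ and
\begin{equation}\label{for:estimates}
\|e_z(a)\|_z\leq R(X_z)\,|a|_z,\qquad \|\alpha\|_z\leq\frac{R(X_z)}{\cosh t}\,|p_z(\alpha)|_z
\end{equation}
for all $a\in\CC^I$ and $\alpha\in F_z^0$. Moreover there is a sequence $t_l\to\infty$ along which $t^{-1}\log R(X_z)$ tends to $0$ for almost all $(X,\theta)$.
\end{lemma}

\begin{proof}
We have $\omega_z=(\cosh t)^{-1}\cdot(\cosh t)\,\omega_z$. By the definition of $|\cdot|_z$, it is therefore enough to prove~\eqref{for:estimates} at $z=0$ for all $X$. In this proof $K$ denotes constants that depend only on $\mu$.

Let $\rho=\rho(X)$ be the minimum of $1$ and of the length of the shortest saddle connection. Let $\sigma=\sigma(X)>0$ be the best constant in the Poincar\'e inequality
$$
\sigma\inf_{c\in\CC}\int_C|u-c|^2\,|\omega|^2\leq\int_C|du|^2,\qquad u\in W^{1,2}(C).
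$$
The discs $\{|w_i|^{k_i}<\rho/2\}$ are embedded and disjoint. The residue of $w_i^{-j}\alpha$ is a Taylor coefficient of $\alpha$. Integrating $|\alpha|^2$ over the $i$-th disc bounds it by $K\rho^{-j/k_i}\|\alpha\|_0$. Thus $\|e_0(a)\|_0\leq K\rho^{-1}|a|_0$.

Now let $\alpha=f\omega$ be in $F_0^0$ and let $a=p_0(\alpha)$. Let $\psi$ be a cut-off function supported in these discs, equal to $1$ on the discs of half the radius in $w_i$, and with $\int|d\psi|^2\leq K$. The function $u=f-\psi P_a$ is smooth and satisfies $\overline\partial u=-P_a\overline\partial\psi$. By Stokes' formula,
$$
\int_C|du|^2=2\int_C|\overline\partial u|^2\leq K\rho^{-2}|a|_0^2 .
$$
The function $w_i^{-j}\omega/dw_i$ is bounded, so $\psi P_a$ has norm at most $K|a|_0$ in $L^2(|\omega|^2)$. Since $\alpha$ is orthogonal to $\omega$, the function $f$ has mean zero. The Poincar\'e inequality then gives
$$
\|\alpha\|_0\leq K\big(1+\sigma^{-1/2}\rho^{-1}\big)|a|_0 .
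$$

We can thus take $R=K\rho^{-1}(1+\sigma^{-1/2})$. The affine map $X\to X_z$ preserves the area and distorts lengths by a factor at most $e^t$. So each of $\rho$ and $\sigma^{1/2}$ is divided by at most $e^t$, and $R(X_z)\leq e^{2t}R(X)$.

Finally, for fixed $t$ and random $(X,\theta)$, the law of $X_z$ is $\nu$. Hence $t^{-1}\log R(X_z)$ tends to $0$ in probability, and almost surely along a subsequence.
\end{proof}

\begin{proof}[End of the proof of Proposition~\ref{prop:jets}]
We fix a point $X$ for which Lemma~\ref{lem:growth} holds for $H$ and $H^0$, and for which the last statement of Lemma~\ref{lem:estimates} holds for almost all $\theta$. Let $r$ be the maximal rank of the restriction of $e_z$ to $\CC^J$, and let $s=|J|-r$. This rank is attained outside a discrete subset of $\DD$. By Lemma~\ref{lem:exact}, both $r$ and $s$ are at most $g-1$. If $J=\{(i,1)\}$ then $r=1$, because the canonical system has no base point.

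\medskip
\noindent\underline{\em Construction of a holomorphic section.}
Let $\epsilon_J$ be the standard generator of $\bigwedge^{r+s}\CC^J$. We apply to it the coproduct $\bigwedge^{r+s}\CC^J\to\bigwedge^r\CC^J\otimes\bigwedge^s\CC^J$, and then $\bigwedge^re_z$ on the first factor. We obtain a holomorphic section $\xi_z$ of $\bigwedge^rF_z^*\otimes\bigwedge^s\CC^I$.

Let $z$ be a point of maximal rank. Choose a basis $v_1,\ldots,v_{r+s}$ of $\CC^J$ that is orthonormal for $|\cdot|_z$ and whose last $s$ vectors lie in the kernel of $e_z$. By Lemma~\ref{lem:exact} we can write $v_{r+l}=p_z(\alpha_l)$ with $\alpha_l\in F_z^0$. We have
$$
\epsilon_J=c\;v_1\wedge\ldots\wedge v_{r+s},\qquad |c|=|\epsilon_J|_z=(\cosh t)^{A(J)}.
$$
Only one term of the coproduct survives the application of $\bigwedge^re_z$. Thus $\xi_z=(1\otimes\bigwedge^sp_z)(\xi_z')$, where
$$
\xi'_z=c\;e_z(v_1)\wedge\ldots\wedge e_z(v_r)\otimes\alpha_1\wedge\ldots\wedge\alpha_s\neq0 .
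$$
The map $p_z$ is injective for all $z$, so its image is a subbundle. By continuity, $\xi'_z$ extends to a holomorphic section of $\bigwedge^rF_z^*\otimes\bigwedge^sF^0_z$ on the whole disc. At the points of maximal rank, \eqref{for:estimates} gives
\begin{equation}\label{for:xi}
\|\xi'_z\|_z\leq R(X_z)^{|J|}(\cosh t)^{A(J)-s}.
\end{equation}

Let $\delta_z$ be the section of $\bigwedge^gF_z$ given by Lemma~\ref{lem:growth}. Contraction with $\delta_z$ is an isomorphism from $\bigwedge^rF_z^*$ to $\bigwedge^{g-r}F_z$, which multiplies norms by $\|\delta_z\|_z$. Applying it to $\xi'_z$, we get a non-zero holomorphic map
$$
\Psi:\DD\to{\textstyle\bigwedge^{g-r}}H\otimes{\textstyle\bigwedge^s}H^0,\qquad\|\Psi(z)\|_z=\|\xi'_z\|_z\,\|\delta_z\|_z .
$$

\medskip
\noindent\underline{\em Growth of this section.}
We endow the target of $\Psi$ with the fixed norm $\|\cdot\|_0$. By~\eqref{for:qc}, \eqref{for:xi} and Lemmas~\ref{lem:growth} and~\ref{lem:estimates}, we have $\|\Psi(z)\|_0\leq Ke^{Kt}$ for some $K$. This holds first at the points of maximal rank, and then everywhere by continuity. For almost all $\theta$, the same lemmas bound the exponential growth rate of $\|\Psi\|_0$ along the sequence $t_l$ by
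$$
\beta=\big(A(J)-s\big)-\sum_{i=1}^g\lambda_i+\sum_{i=1}^{g-r}\lambda_i+\sum_{i=2}^{s+1}\lambda_i .
$$
The first term comes from $\xi'_z$, the second from $\delta_z$, and the last two from the comparison of $\|\cdot\|_0$ with $\|\cdot\|_z$. Lemma~\ref{lem:sub} gives $\beta\geq0$, which is~\eqref{for:jets}.
\end{proof}

We will need the following variant. For Teichm\"uller curves it is contained in~\cite{YuZuo}.

\begin{lemma}\label{lem:half}
In the principal stratum, every Hodge subbundle $W$ of rank $2h$ with $W_\CC\subset H^0$ satisfies $\lambda_1^W+\ldots+\lambda_h^W\leq h/2$.
\end{lemma}

\begin{proof}
Let $E_z(\alpha)=({\rm Res}_{x_i}\,w_i^{-1}\alpha)_{1\leq i\leq n}\in\CC^n$. This map is injective on $F_z^0$, because a form that vanishes at all the $x_i$ is a multiple of $\omega_z$. By~\eqref{for:estimates}, its norm is at most $\sqrt n\,R(X_z)(\cosh t)^{1/2}$. Let $\delta_z$ be the section attached to $W$ by Lemma~\ref{lem:growth}. Lemma~\ref{lem:sub} applies to $\Psi=(\bigwedge^hE_z)(\delta_z)$ with $\beta=h/2-\sum\lambda_i^W$.
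\end{proof}

\section{Computing the extremal values}

In this section we first deduce Theorems~\ref{th:main} and~\ref{th:lower} from Proposition~\ref{prop:jets}. We then construct the surfaces of Theorem~\ref{th:examples}.

\subsection{Consequences of the jet inequality}

\begin{proof}[Proof of Theorem~\ref{th:main} and Corollary~\ref{cor:squares}]
Let $u_1\leq\ldots\leq u_{2g-2}$ be the numbers $\lambda_i$ and $1-\lambda_i$ for $i\geq2$. Let $y_1\leq\ldots\leq y_{2g-2}$ be the elements of $\Sp(\mu)$. Both families have sum $g-1$. We apply Proposition~\ref{prop:jets} to a set $J$ that indexes $y_1,\ldots,y_N$. The left-hand side of~\eqref{for:jets} is a sum of $N$ distinct members of the first family, so
$$
u_1+\ldots+u_N\leq y_1+\ldots+y_N
$$
for all $N$. Karamata's inequality gives~\eqref{for:main}. For strictly convex $\varphi$, equality holds only if $u_l=y_l$ for all $l$.

We now take $\varphi(x)=x^2-x$. We have $\sum_{j=1}^{k-1}\varphi(j/k)=-(k^2-1)/(6k)$ and $\varphi(\lambda_1)=0$. So~\eqref{for:main} becomes
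$$
\sum_{i=1}^g\lambda_i(1-\lambda_i)\leq\kappa(\mu).
$$
The corollary follows from~\eqref{for:EKZ}.
\end{proof}

We write $x_+=\max(x,0)$. For $0\leq\tau\leq1/5$ and $k\geq 2$ we set
$$
f_\tau(k)=\frac{k^2-1}{12k}-\frac{\tau(k-1)}2+\sum_{j=1}^{k-1}\Big(\tau-\frac jk\Big)_+ .
$$

\begin{lemma}\label{lem:f}
We have $f_\tau(k)\geq\frac3{10}(k-1)\big(\frac15-\tau\big)$.
\end{lemma}

\begin{proof}
At most $(k-1)/5$ indices satisfy $j/k<1/5$. The slope of $\tau\mapsto f_\tau(k)$ is therefore at most $-\frac3{10}(k-1)$, and it is enough to show that $f_{1/5}(k)\geq0$. For $k=2,3,4$ this number equals $1/40$, $1/45$ and $1/80$. For $k\geq5$, the trapezoidal rule overestimates the integral of the convex function $(1/5-x)_+$ over $[0,1]$. So the sum over $j$ is at least $k/50-1/10$, and
$$
f_{1/5}(k)\geq\frac{k^2-1}{12k}-\frac{k-1}{10}+\frac k{50}-\frac1{10}=\frac{k^2-25}{300k}\geq0.\qedhere
$$
\end{proof}

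\begin{proof}[Proof of Theorem~\ref{th:lower}]
We may assume that $\tau=\lambda_m$ is smaller than $1/5$. We apply~\eqref{for:main} to $\varphi(x)=(\tau-x)_+$. We then use the identity $(\tau-x)_+=(x-\tau)_+-(x-\tau)$, and the bound $\sum_{i\geq2}\lambda_i\geq\kappa(\mu)-1$ given by~\eqref{for:EKZ}. We obtain
$$
\sum_{i=2}^g\Big((\lambda_i-\tau)_++(\lambda_i-1+\tau)_+\Big)\geq\sum_{i=1}^nf_\tau(k_i)-1 .
$$
Each term on the left is at most $1$, and vanishes for $i\geq m$. Thus the left-hand side is at most $m-2$. By Lemma~\ref{lem:f}, we get $m-1\geq\frac35(g-1)(\frac15-\tau)$.
\end{proof}

\subsection{Cyclic covers}
Let $T=\RR^2/\ZZ^2$, and let $S$ be a connected cover of $T$ branched over torsion points. Up to scaling, $S$ is a square-tiled surface. Let $M(S)$ be the sum of the moduli of its horizontal cylinders. By~\cite[Theorem 4]{EKZ}, the closed orbit of $S$ satisfies
\begin{equation}\label{for:moduli}
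\frac{\pi^2}{3}\ca=\text{mean value of $M$ on the finite set }\SL_2(\ZZ)\cdot S .
\end{equation}
The number $M(S)$ is the average, over the horizontal circles of $T$, of the sum of the inverse lengths of their closed lifts. In a $\ZZ/q\ZZ$-cover, a circle of length one with monodromy $x$ has $\gcd(x,q)$ lifts of length $q/\gcd(x,q)$. It thus contributes $\gcd(x,q)^2/q$.

\begin{lemma}\label{lem:gcd}
The mean value of $\gcd(x,q)^2/q$ over the primitive vectors $(x,y)$ of $(\ZZ/q\ZZ)^2$ is $1$.
\end{lemma}

\begin{proof}
By the Chinese remainder theorem we may assume that $q=p^m$ is a prime power. For $1\leq j\leq m$, the probability that $p^j$ divides $x$ is $p^{1-j}/(p+1)$. The mean value of $\gcd(x,q)^2$ is therefore
$$
1+\sum_{j=1}^m(p^{2j}-p^{2j-2})\frac{p^{1-j}}{p+1}=p^m.\qedhere
$$
\end{proof}

Assume that $\ZZ/q\ZZ$ acts on $S$ by translations. For a character $\chi$ of this group, let $H_\chi\subset H^1(S,\CC)$ be the corresponding eigenspace. The real points of $H_\chi+H_{\overline\chi}$ form a Hodge subbundle $W_\chi$ over the orbit of the pair formed by $S$ and the action. Assume that $\dim H_\chi=2$. If $\chi$ is real, then $W_\chi$ has rank two. Otherwise it has rank four and carries an invariant complex structure, so that its exponents have even multiplicities. In both cases the exponents of $W_\chi$ are $\pm\lambda(\chi)$ for a single number $\lambda(\chi)\geq0$.

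\subsection{The exponents $1/4$ and $2/9$}
Let $p$ be $2$ or $3$, let $q$ be a multiple of $p^2$, and let $N>1$ be prime to $q$. Let $\sigma\subset T$ be the horizontal segment from $0$ to $u=(1/N,0)$. Let $a=(0,1)\in H_1(T,\ZZ)$ and $\varepsilon=\pm1$. We denote by $S$ the $\ZZ/q\ZZ$-cover of $T$ that is branched over $0$ and $u$ and whose monodromy is given by the intersection numbers
$$
\gamma\longmapsto\gamma\cdot a+\varepsilon\,\frac qp\;\gamma\cdot\sigma .
$$
It is connected and has $2q/p$ zeros of order $p-1$. Thus
$$
g-1=\frac{q(p-1)}p,\qquad \frac{\kappa(\mu)}{g-1}=\frac{p+1}{6p}.
$$
For $p=2$ we get all odd $g\geq3$ and the ratio $1/4$. For $p=3$ we get all $g\geq7$ congruent to $1$ modulo $6$ and the ratio $2/9$. So the last two cases of Theorem~\ref{th:examples} follow from the next statement.

\begin{proposition}
The orbit of $S$ satisfies $\ca=3/\pi^2$ and $\lambda_2=\ldots=\lambda_g=(p+1)/(6p)$.
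\end{proposition}

\begin{proof}
Let $\Gamma\subset\SL_2(\ZZ)$ be the principal congruence subgroup of level $Np$. Let $A\in\SL_2(\ZZ)$ and $B\in\Gamma$. The segments $BA\sigma$ and $A\sigma$ have the same endpoints in $T$. They differ by the homology class $(B-1)Au$, which is divisible by $p$. Therefore the monodromy of $BA\cdot S$ is
\begin{equation}\label{for:monodromy}
\gamma\longmapsto\gamma\cdot BAa+\varepsilon\,\frac qp\;\gamma\cdot A\sigma .
\end{equation}

\medskip
\noindent\underline{\em The Siegel-Veech constant.}
Fix $A$ and a horizontal circle $\gamma$. As $B$ varies in $\Gamma$, the vector $BAa$ is uniformly distributed among the primitive vectors of $(\ZZ/q\ZZ)^2$ that are congruent to $Aa$ modulo $p$. This set is stable under translation by $\frac qp\ZZ^2$, because every prime factor of $q$ divides $q/p$. So the second term of~\eqref{for:monodromy}, which does not depend on $B$, does not affect the distribution of the monodromy of $\gamma$. Averaging over $A$, we find the distribution of a coordinate of a uniform primitive vector. Lemma~\ref{lem:gcd} and~\eqref{for:moduli} give $\frac{\pi^2}3\ca=1$. By~\eqref{for:EKZ}, the mean value of $\lambda_2,\ldots,\lambda_g$ is $(p+1)/(6p)$.

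\medskip
\noindent\underline{\em The individual exponents.}
We argue by induction on $q$. The characters that are trivial on $q/p$ come from an unramified cover of $T$, so together they only contribute the tautological plane. Any other character $\chi$ has non-trivial monodromy around both branch points, and $\dim H_\chi=2$. Its order $d$ is such that $q/d$ is prime to $p$. The quotient cover of degree $d$ is of the same type as $S$, possibly with another sign $\varepsilon$. If $d<q$, the induction hypothesis gives $\lambda(\chi)=(p+1)/(6p)$.

It remains to show that $\lambda(\chi)$ is the same for all characters of order $q$, since the mean value then determines it. Let $\chi$ and $\chi^j$ be two such characters. We have $\lambda(\chi)=\lambda(\overline\chi)$ and $p\leq3$, so we may assume that $j\equiv1$ modulo $p$. Choose $B\in\SL_2(\ZZ)$ congruent to the identity modulo $N$ and to ${\rm diag}(j^{-1},j)$ modulo $q$. Then $B\in\Gamma$. By~\eqref{for:monodromy}, the monodromy of $B\cdot S$ is $j$ times that of $S$. In other words, the orbit of $S$ with its action of $\ZZ/q\ZZ$ contains the same surface with the action twisted by $j$. Hence $\lambda(\chi^j)=\lambda(\chi)$.
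\end{proof}

\subsection{The exponent $1/2$}
Let $Y$ be a double cover of $T$ branched over two torsion points. It has genus two and two simple zeros. We denote by $\iota$ its deck involution, and by $\Lambda\subset H^1(Y,\ZZ)$ the lattice of anti-invariant classes, which is saturated of rank two. Let $d\geq1$. Each primitive vector $c\in\Lambda/d\Lambda$ defines a connected unramified $\ZZ/d\ZZ$-cover $S_c\to Y$. It lies in the principal stratum of genus $g=d+1$, for which $\kappa(\mu)=d/4$.

\begin{proposition}
The orbit of $S_c$ satisfies $\lambda_2=\ldots=\lambda_g=1/2$.
\end{proposition}

\begin{proof}
All the eigenspaces $H_\chi$ with $\chi\neq1$ have dimension two. So does the complement of the tautological plane in $H^1(Y,\CC)$. Lemma~\ref{lem:half} thus gives $\lambda_i\leq1/2$ for all $i\geq2$. It is then enough to show that the mean value over $c$ of $\sum\lambda_i$ is $1+d/2$. By~\eqref{for:EKZ}, this amounts to showing that the mean value of $\frac{\pi^2}3\ca$ is $1+d/4$.

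Let $A\in\SL_2(\ZZ)$. A horizontal circle of $T$ that avoids the branch points lifts to $A\cdot Y$ in one of two ways.
\begin{itemize}
\item It lifts to one circle of length two. This circle is invariant under $\iota$, so all classes of $\Lambda$ vanish on it. Its contribution to $M(A\cdot S_c)$ is $d/2$.
\item It lifts to two circles $\gamma$ and $\iota\gamma$ of length one. Their complement is a ramified double cover of an annulus, so it is connected. Hence there is a closed curve $\gamma'$ with $\gamma'\cdot\gamma=1$ and $\gamma'\cdot\iota\gamma=0$. The class dual to $\gamma'-\iota\gamma'$ is anti-invariant and takes the value $\pm1$ on $\gamma$. So $c(\gamma)$ is a coordinate of $c$ in some basis of $\Lambda$. By Lemma~\ref{lem:gcd}, the mean contribution of the two circles is $2$.
\end{itemize}
Let $y$ be the proportion of circles of the second kind, averaged over $A$. By~\eqref{for:moduli}, the mean value over $c$ of $\frac{\pi^2}3\ca$ is $2y+(1-y)d/2$. The number $y$ does not depend on $d$. For $d=1$ we have $\frac{\pi^2}3\ca=5/4$, because $\lambda_2=1/2$ in the principal stratum of genus two (see~\cite{Bai} and~\cite{EKZ}). Therefore $y=1/2$, and the mean value is $1+d/4$.
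\end{proof}

This completes the proof of Theorem~\ref{th:examples}.

\begin{proof}[Proof of Corollary~\ref{cor:extremal}]
The first statement follows from Theorems~\ref{th:lower} and~\ref{th:examples}. By~\eqref{for:EKZ} we have $\lambda_2\geq(\kappa(\mu)-1)/(g-1)$. The ratio $\kappa(\mu)/(g-1)$ is at least $2/9$ if all $k_i\leq3$, and it equals $1/4$ in the principal stratum. Theorem~\ref{th:examples} attains both values in unbounded genus. Finally, Proposition~\ref{prop:jets} with $J=\{(1,1)\}$ gives $\lambda_g\leq1/k_1\leq1/2$, and Theorem~\ref{th:examples} attains this bound in every genus.
\end{proof}

\end{document}
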